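\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\M{{\mathcal M}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\Kbar{{\overline K}}
\def\vbar{{\bar v}}
\def\Zh{{\widehat{\Z}'}}
\def\Qlbar{{\overline{\Q}_\ell}}
\def\pf{{\mathrm{pf}}}
\def\Fr{{\mathrm{Fr}}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\End{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}
\title[The section conjecture for affine curves]{The section conjecture for affine curves in positive characteristic}
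\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finitely generated field of characteristic $p>0$ and transcendence degree at least two. We prove Grothendieck's Section Conjecture for every smooth affine curve over $K$: a section of the \'etale fundamental group is either cuspidal or induced by a unique point over the perfect closure of $K$. In particular, the conjecture holds for the generic punctured curve over every finite extension of the function field of $\M_{g,n/\F_q}$. We deduce a description of the points of an arbitrary affine $K$-variety in terms of sections.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, proper, geometrically connected curve over a field $K$, and let $U\subset X$ be a nonempty open subset. The \'etale fundamental group of $U$ is an extension
\begin{equation}\label{seq}
1\to\pi_1(U_\Kbar)\to\pi_1(U)\to G_K\to1 .
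\end{equation}
The Galois group $G_K$ does not change when $K$ is replaced by its perfect closure $K^\pf$. So every $x\in U(K^\pf)$ gives a section $s_x$ of \eqref{seq}, defined up to conjugation by $\pi_1(U_\Kbar)$. A section is \emph{cuspidal} if its image lies in a decomposition group at a point of $X-U$. Grothendieck's section conjecture predicts that, for a hyperbolic curve over an infinite finitely generated field, every section is of one of these two kinds.

Hain \cite{hain} proved the conjecture for the generic proper curve of genus $g\geq5$ in characteristic zero, and Watanabe \cite{wat} proved it for $g\geq 4$ in characteristic $p$. In both cases the sequence has no sections at all; see also \cite{llss}. Luo and Watanabe \cite{lw} recently treated generic pointed curves in characteristic zero. These theorems concern particular curves over particular fields. Over $p$-adic fields a proof for all proper hyperbolic curves has been announced in \cite{oai}. The weaker birational conjecture, in which $U$ is replaced by its generic point, is due to Koenigsmann \cite{koe2} over $p$-adic fields. There are conditional results on it in \cite{hoshi,stix2,st}, and results under a stronger lifting hypothesis in \cite{bre,pop}.

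In this paper we prove the conjecture for all affine curves over almost all finitely generated fields of positive characteristic. One puncture suffices, and the curve need not be hyperbolic or non-isotrivial.

\begin{bigtheorem}\label{thm1}
Let $K$ be a finitely generated field of characteristic $p>0$ and transcendence degree at least $2$ over $\F_p$. Suppose that $U\neq X$. For every section $s$ of \eqref{seq} there is a unique $x\in X(K^\pf)$ such that $s(G_K)$ lies in a decomposition group at $x$. Consequently $x\mapsto s_x$ is a bijection from $U(K^\pf)$ to the set of conjugacy classes of non-cuspidal sections.
\end{bigtheorem}

Every smooth affine curve has a smooth completion after a finite purely inseparable extension of $K$, so the smoothness of $X$ is no restriction.

There is a version in all dimensions. Let $s$ be a section of $\pi_1(V)\to G_K$. A \emph{neighborhood} of $s$ is a connected finite \'etale cover $V'\to V$ together with a lift of $s$. We say that $s$ \emph{escapes to infinity} if some function $V'\to\A^1_K$ on some neighborhood carries it to a cuspidal section of $\pi_1(\A^1_K)$.

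\begin{bigtheorem}\label{thm2}
Let $K$ be as in Theorem \ref{thm1}, and let $V$ be a geometrically connected affine $K$-scheme of finite type. Then $x\mapsto s_x$ is a bijection from $V(K^\pf)$ to the set of conjugacy classes of sections that do not escape to infinity.
\end{bigtheorem}

\begin{bigcorollary}\label{cor3}
Let $K$, $X$ and $U$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item The sequence \eqref{seq} splits if and only if $X(K^\pf)\ne\emptyset$.
\item A section of $\pi_1(X)\to G_K$ comes from a point of $X(K^\pf)$ if and only if it lifts to $\pi_1(U)$.
\item If $g\geq3$ and $n\geq1$, the section conjecture holds for the complement of the tautological points in the generic curve of type $(g,n)$, over every finite extension of the function field of $\M_{g,n/\F_q}$.
\end{enumerate}
\end{bigcorollary}

Two cases remain open. We do not prove the conjecture for proper curves, although Corollary \ref{cor3} reduces it to lifting a section across a single closed point. When $K$ has transcendence degree one, our argument applies only to the generic point of $X$.

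The first tool is wild ramification. An affine curve in characteristic $p$ has so many \'etale covers that, locally at a divisor of $K$, it behaves like its generic point (\S\ref{local}). We use this to attach to a section a valuation above each divisor. The statement is modelled on the $p$-adic theorem of Pop and Stix \cite{ps}, and the covers are of the kind used by Kedlaya \cite{ked1}. The second tool is the semicontinuity of Newton polygons of $\ell$-adic sheaves. It shows that a non-cuspidal section meets the boundary along only finitely many divisors (\S\ref{infinity}).

We then induct on the transcendence degree. The residue of a section along a divisor is a section for the generic point of a curve, so the induction starts with such sections over global function fields (\S\ref{global}). There we use Drinfeld's construction of elliptic curves from Galois representations, followed by a pigeonhole argument with units. The idea of attaching an elliptic curve to a birational section comes from Stix's work over number fields \cite{stix2}.

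\section{Fundamental Groups}\label{setup}

From now on $K$ is an infinite finitely generated field of characteristic $p$, and $\ell$ denotes a prime different from $p$. Put $G=G_K=\Aut(\Kbar/K)$ and $\Zh=\prod_{\ell\ne p}\Z_\ell$. We let $U$ be \emph{either a nonempty affine open subset of $X$ or the generic point of $X$}.

\subsection{Sections as Galois actions}
Let $R$ be the ring of functions on a universal cover of $U_\Kbar$, and let $\Omega$ be its fraction field. Every finite \'etale $R$-algebra splits, and $\pi_1(U)=\Aut(R/\cO(U))$. If $U$ is the generic point, then $R=\Omega$ is a separable closure of $\Kbar(X)$.

By a \emph{point} of $\Omega$ we mean a valuation ring of $\Omega$, other than $\Omega$, that contains $\Kbar$. It has residue field $\Kbar$ and lies over a point of $X(\Kbar)$. The decomposition groups are the stabilizers of the points.

Fix a section $s$. It makes $G$ act on $R$, extending the action on $\Kbar$. Replacing $K$ by a finite extension replaces $G$ by an open subgroup and does not change $R$. Every element of $R$ is fixed by an open subgroup. We shall prove the following form of Theorem \ref{thm1}, which is suited to induction.

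\begin{theorem}\label{main}
Suppose that $K$ has transcendence degree at least $2$, or that $U$ is the generic point. Then $G$ fixes exactly one point of $\Omega$.
\end{theorem}

\begin{lemma}\label{units}
For $g\in R$, the polynomial $\Psi_g=T^{p+1}-gT+1$ has $p+1$ roots in $R^\times$. In particular $g$ is a sum of two units. Let $w$ be a valuation of $\Omega$. If $w(g)\ge0$, all the roots have value $0$. If $w(g)<0$, one root has value $-w(g)$ and the others have value $w(g)/p$.
\end{lemma}

\begin{proof}
In $R[T]/(\Psi_g)$ we have $T(g-T^p)=1$ and $\Psi_g'=-T^{-1}$. So this algebra is \'etale, hence split. A root $u$ is a unit, and $g=u^p+u^{-1}$. The values of the roots are read off the Newton polygon.
\end{proof}

\subsection{Places and Kummer classes}
Fix a normal projective model $B$ of $K$. A \emph{place} of $K$ is the discrete valuation $v$ of a prime divisor of $B$; its residue field is denoted by $k(v)$. The places of an algebraic extension of $K$ are the extensions of these. ``Almost all'' means all but finitely many. A place $\vbar$ of $\Kbar$ has value group $\Q$, and has decomposition, inertia and wild inertia groups $D\supset I\supset P$ in $G$. We have $D/I=G_{k(v)}$ and $I/P=\Zh(1)$.

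Let $u\in R^\times$ be fixed by $G$, and let $n$ be prime to $p$. The $n$th roots of $u$ lie in $R$, so Kummer theory gives
$$u=c\,y^n,\qquad c\in K^\times,\quad y\in(R^\times)^G .$$
The classes of the elements $c$ define the \emph{Kummer class}
$$\kappa(u)\in\widehat{K^\times}:=\varprojlim_{p\nmid n}K^\times/K^{\times n}.$$
It has a valuation $v(\kappa(u))\in\Zh$ at each place. The group $K^\times$ is the product of a finite group and a free abelian group, so $(K^\pf)^\times$ embeds in $\widehat{K^\times}$.

A normal finitely generated $\F_p$-domain has finitely generated unit group and class group \cite[Ch.~2, \S7]{lang}. So $B$ has arbitrarily small affine open subsets $\Spec O$ with $O$ factorial. If $v(\kappa(u))=0$ at every place of such an $O$, then $\kappa(u)\in O^\times\otimes\Zh$.

\section{Local Sections}\label{local}

Fix a place $\vbar$ of $\Kbar$. In this section all valuations of $\Omega$ extend $\vbar$, so their value groups contain $\Q$. If $w$ is $D$-invariant, let $J_w\subset I$ be the kernel of the action of $D$ on its residue field.

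\begin{lemma}\label{kummer}
Suppose that $w$ is $D$-invariant and that $I/J_w$ is pro-$p$. Let $u\in R^\times$ be fixed by $D$, and let $n$ be prime to $p$. If $w(u)=0$, then $I$ fixes the $n$th roots of $u$. If $w(u-1)>0$, then $D$ fixes one of them.
\end{lemma}

\begin{proof}
The roots have distinct residues. So $I$ acts on them through a homomorphism $I/J_w\to\mu_n$, which is trivial. In the second case $D$ fixes the root with residue $1$.
\end{proof}

We shall use Koenigsmann's theorem \cite{koe1}: a field has a nontrivial henselian valuation if a Sylow subgroup of its absolute Galois group is not procyclic, is not $\Z_2\rtimes\Z/2$, and has a nontrivial abelian closed normal subgroup. Recall also that a finitely generated field has no nontrivial henselian valuation; it is finite or Hilbertian, see \cite[Lemma 15.5.4]{fj}.

\begin{proposition}\label{valuation}
There is a $D$-invariant valuation $w$ of $\Omega$ such that
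\begin{enumerate}
\item $I/J_w$ is pro-$p$;
\item the residue field of $w$ is either $\overline{k(v)}$ or a separably closed field of transcendence degree one over $\overline{k(v)}$.
\end{enumerate}
Moreover, $D$ fixes at most one point of $\Omega$.
\end{proposition}

\begin{proof}
Fix $\ell$. Let $u\in R^\times$ be fixed by an open subgroup $D_1\subset D$. Write $u=c_ny_n^{\ell^n}$ with $c_n\in\Kbar^\times$ and $y_n\in R^\times$ both fixed by $D_1$. Put $\nu(u)=\lim\vbar(c_n)\in\Q_\ell$. This defines a $D$-invariant homomorphism $\nu:R^\times\to\Q_\ell$ that agrees with $\vbar$ on $\Kbar^\times$. Call a valuation $w$ of $\Omega$ \emph{compatible} if $\nu(u)=0$ for all $u\in R^\times$ with $w(u)=0$. The set of compatible valuations is stable under $D$.

\smallskip
\emph{Step 1: a compatible valuation exists.} Let $F$ be the henselization of $K$ at $\vbar$, and let $\pi$ be a uniformizer. Let $U'\to U_F$ be a neighborhood of $s|_D$. Choose a regular proper model $\cX$ of its function field over $\cO_F$. The special fiber $Y$ is geometrically connected, and $\pi_1(\cX)=\pi_1(Y)$.

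We use the weight argument of \cite[Prop.~91]{stix1}. The section induces a $D$-equivariant map $I\to H_1(Y_{\overline{k(v)}},\Z_\ell)$. It factors through $\Z_\ell(1)$, which has weight $-2$. The target is torsion-free with weights $0$ and $-1$, so the map is zero. If $\ell$ divided the multiplicity of every component of $Y$, then $\pi^{1/\ell}$ would define a $\mu_\ell$-torsor over $\cX$. The group $I$ acts nontrivially on this torsor, which is a contradiction. Hence $F(U')$ has a valuation extending $v$ in whose value group $v(\pi)$ is not divisible by $\ell$.

This condition is closed in the constructible topology on the space of valuations. By compactness, the union of the fields $F(U')$ has such a valuation. The field $\Omega^D$ is purely inseparable over that union. So $\Omega$ has a valuation $w_0$ with $v(\pi)\notin\ell\, w_0((\Omega^D)^\times)$.

Suppose that $w_0(u)=0$. Then $\vbar(c_n)$ is divisible by $\ell^n$ in the value group of $\Omega^{D_1}$. That group contains the value group of $\Omega^D$ with finite index. Hence $\vbar(c_n)\to0$ in $\Q_\ell$, and $w_0$ is compatible.

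\smallskip
\emph{Step 2: uniqueness of the real part.} For a compatible $w$ and $g\in R$, put
$$\omega(g)=\sup\{r\in\Q: w(g)\ge r\}\in[-\infty,\infty].$$
We claim that $\omega$ does not depend on $w$.

The map $\nu$ induces a homomorphism $\nu_w:w(R^\times)\to\Q_\ell$ that is the identity on $\Q$. By Lemma \ref{units}, the values of $\nu$ on the roots of $\Psi_g$ are
$$-\theta(g),\ \theta(g)/p,\ \ldots,\ \theta(g)/p,\qquad\text{where }\ \theta(g)=\nu_w\big(\min(0,w(g))\big).$$
This multiset determines $\theta(g)$, so $\theta$ is independent of $w$.

Suppose that compatible valuations $w,w'$ gave $\omega(g)>\omega'(g)$. Choose $b_1,b_2\in\Kbar^\times$ with $\vbar(b_1)\ne\vbar(b_2)$ and $w(b_ig)>0>w'(b_ig)$ for $i=1,2$. Computing with $w$ gives $\theta(b_1g)=\theta(b_2g)=0$. Computing with $w'$ gives $\theta(b_1g)-\theta(b_2g)=\vbar(b_1)-\vbar(b_2)\neq0$. This proves the claim. In particular $\omega$ is $D$-invariant.

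\smallskip
\emph{Step 3: the case of a point.} Suppose that $\omega(g)=\pm\infty$ for some $g\neq0$. Then $\cO_{w_0}\Kbar$ is a point $x$ of $\Omega$, and $w_0$ is the composite of $x$ and $\vbar$. An element $h\in R$ is regular at $x$ if and only if $\omega(h)>-\infty$, and it vanishes there if and only if $\omega(h)=\infty$. By Riemann--Roch these data determine $x$. So $D$ fixes $x$, and we take $w=w_0$, for which $J_w=I$.

Conversely, suppose that $D$ fixes a point. Its composite with $\vbar$ is compatible, by Lemma \ref{kummer} applied to open subgroups of $D$. So the point is determined by $\omega$. This proves the last assertion of the proposition.

\smallskip
\emph{Step 4: the remaining case.} Now $\omega$ extends to a $D$-invariant real valuation of $\Omega$. Let $\lambda$ be its residue field. If $\lambda=\overline{k(v)}$, take $w=\omega$. Otherwise $\lambda$ has transcendence degree one over $\overline{k(v)}$, and the value group is $\Q$. We show that $\lambda$ is then separably closed.

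Let $R^\circ=\{g\in R:\omega(g)\geq0\}$. Suppose that $\omega(g)=0$, and take $b\in\Kbar$ with $\vbar(b)<0$. The root $u$ of $\Psi_{bg}$ of positive value satisfies $(bu)g=1+u^{p+1}$. So the residue of $g$ is invertible in the image of $R^\circ$. Every element of $\lambda^\times$ is a quotient of two such residues, so $R^\circ\to\lambda$ is surjective.

Let $\bar h\in\lambda[T]$ be separable and nonconstant, and lift it to $h_0\in R^\circ[T]$. Choose $N>\deg h_0$ prime to $p$, and $\epsilon\in\Kbar^\times$ with $\vbar(\epsilon)>0$. Put
$$h=h_0+\epsilon T^N,\qquad H=h\,(h')^p+\epsilon\,(T^Nh'+1)^p .$$
The leading coefficient of $H$ lies in $\Kbar^\times$. Also $H'=(h')^{p+1}$ and $H\equiv\epsilon\bmod h'$. So $R[T]/(H)$ is finite \'etale, and $H$ splits over $R$. Its reduction $\bar h\,(\bar h')^p$ is nonzero, and therefore splits over $\lambda$. Thus $\lambda$ is separably closed.

Put $J=J_\omega$. The group $D/J$ is the absolute Galois group of $\lambda^D$, so it is torsion-free. If $I/J$ is pro-$p$, take $w=\omega$. If not, then for some $\ell'\ne p$ a Sylow $\ell'$-subgroup of $D/J$ meets $I/J$ in a normal subgroup isomorphic to $\Z_{\ell'}$ and of infinite index. By Koenigsmann's theorem $\lambda$ has a nontrivial $D$-invariant valuation. Its restriction to $k(v)$ is henselian, hence trivial. So its residue field is $\overline{k(v)}$, and we take for $w$ its composite with $\omega$.
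\end{proof}

Choose such a valuation $w_\vbar$ for one place in each $G$-orbit, and transport it by $G$ to the others. The resulting family also satisfies Proposition \ref{valuation} over every finite extension of $K$. If $f\in\Omega^G$, the sign of $w_\vbar(f)$ depends only on $v$, and we write $w_v$ for $w_\vbar$.

\section{Monodromy at Infinity}\label{infinity}

We need the following consequence of the Langlands correspondence. Algebraicity is proved in \cite{laf,del2}. The statement on Newton polygons is \cite[Thm.~1.3.3]{dk}, which rests on \cite{abe}, together with the openness proved in \cite{ked2}.

\begin{theorem}\label{slopes}
Let $\cF$ be an irreducible lisse $\Qlbar$-sheaf, with determinant of finite order, on a smooth connected variety over $\F_p$. Its Frobenius eigenvalues are algebraic. Fix a $p$-adic valuation of $\overline\Q$. The Newton polygons of $\cF$ at the closed points, normalized by the degree, are constant on a dense open subset. Elsewhere they lie on or above this generic polygon and have the same endpoints.
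\end{theorem}

Suppose that the Frobenius eigenvalues of a lisse sheaf are roots of unity at a Zariski dense set of closed points. By \cite[1.3.4]{del1} its irreducible constituents have determinants of finite order. So Theorem \ref{slopes} shows that its eigenvalues at \emph{all} closed points have $p$-adic valuation zero.

\begin{lemma}\label{airy}
There is a lisse $\Qlbar$-sheaf $\cA$ on $\A^1_{\F_p}$ such that the decomposition group at $\infty$ acts through a finite group, and two Frobenius eigenvalues at $0$ have a ratio that is algebraic of nonzero $p$-adic valuation.
\end{lemma}

\begin{proof}
Let $n=p^3-1$, and take the Fourier transform of the Artin--Schreier sheaf $\mathcal L_{\psi(x^n)}$. It is lisse of rank $n-1$, and all its breaks at $\infty$ equal $n/(n-1)$ \cite[Thm.~17]{katz}. Swan conductors are integers, so inertia at $\infty$ acts irreducibly. By the local monodromy theorem it acts through a finite group. A power of Frobenius therefore acts by a scalar, which becomes $1$ after a twist by a character of $G_{\F_p}$.

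Over $\F_{p^3}$ the eigenvalues at $0$ are, up to a common factor, the Gauss sums of the nontrivial characters of $\F_{p^3}^\times$. By Stickelberger's theorem both $1/(p-1)$ and $2/(p-1)$ occur among their valuations.
\end{proof}

\begin{proposition}\label{finite}
Let $f\in R^G$, and suppose that $w_{v_0}(f)\ge0$ for one place $v_0$. Then the following holds for almost all places $v$. If $D'\subset D$ is a closed subgroup with $D'P=D$, and $w'$ is a $D'$-invariant valuation of $\Omega$ extending $\vbar$, then $w'(f)\geq0$. In particular $w_v(f)\ge0$ for almost all $v$.
\end{proposition}

\begin{proof}
We may assume that $f$ is transcendental over $\F_p$. After multiplying $f$ by an element of $K^\times$, we may assume that $w_{v_0}(f)>0$. The function $f$ defines a homomorphism $G\to\pi_1(\A^1_{\F_p})$. Pulling back $\cA$ gives a representation $\rho$ of $G$.

If $w_v(f)\geq0$, then $J_{w_v}$ acts trivially. So $\rho(I)$ is a pro-$p$ subgroup of an $\ell$-adic Lie group, and is finite. If $w_v(f)<0$, then $D$ maps into a decomposition group at $\infty$, and $\rho(I)$ is again finite. The reduction of $\rho$ modulo $\ell^2$ is unramified at almost all places, and the kernel of reduction is torsion-free. Hence $\rho$ is unramified at almost all places.

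At $v_0$ the group $D$ maps into a decomposition group at $0$. So $\rho$ is unramified there, and $\rho|_D$ is the pullback of the stalk $\cA_0$. By purity, $\rho$ is a lisse sheaf on a smooth open subset $B^\circ\subset B$ that meets the divisor $v_0$.

Suppose that the assertion fails for infinitely many $v$. At each such $v$ where $\rho$ is unramified, $\rho(D)=\rho(D')$ is finite, since $D'$ maps into a decomposition group at $\infty$. So the Frobenius eigenvalues are roots of unity along infinitely many divisors of $B^\circ$, and therefore have valuation zero everywhere. But along $v_0$ they are powers of the eigenvalues of $\cA_0$. This contradicts Lemma \ref{airy}.
\end{proof}

Call $f\in R$ \emph{bounded} if $w_\vbar(f)\ge0$ for some place $\vbar$. Apply Proposition \ref{finite} over finite extensions of $K$. It shows that the bounded elements form a $G$-stable $\Kbar$-subalgebra $R^b\subset R$.

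\begin{corollary}\label{dichotomy}
If $R^b\ne R$, then $G$ fixes a point of $\Omega$.
\end{corollary}

\begin{proof}
Let $f\in R-R^b$. For each $\vbar$ the ring $\cO_{w_\vbar}\Kbar$ does not contain $f$. So it is a point $x(\vbar)$ of $\Omega$, and it is a pole of $f$. Every element of $R$ that is regular at $x(\vbar)$ is bounded. It suffices to show that $x(\vbar)$ does not depend on $\vbar$.

Suppose that two distinct points $x_1,x_2$ occur. Choose a smooth affine curve $Z$ over $\Kbar$, with $\cO(Z)\subset R$ containing $f$ and the roots of $\Psi_f$, such that $x_1$ and $x_2$ give distinct points at infinity of $Z$. Each of the $p+1$ roots is a nonconstant unit, so it vanishes at some point at infinity. By Lemma \ref{units} no two of them vanish at the same point. Hence $Z$ has a third point at infinity.

By Riemann--Roch there is $g\in\cO(Z)$ such that $g$ is regular at $x_1$ and $f-g$ is regular at $x_2$. Then $f=g+(f-g)$ is bounded, a contradiction.
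\end{proof}

\section{Generic Sections over Global Function Fields}\label{global}

This section starts the induction.

\begin{proposition}\label{base}
If $K$ has transcendence degree one and $U$ is the generic point, then $R^b\neq R$.
\end{proposition}

Suppose on the contrary that $R^b=R=\Omega$. Put $M=\Omega^G$, so that $G$ is the absolute Galois group of $M$. Then
\begin{equation}\label{star}
\text{every }g\in M^\times\text{ satisfies }w_v(g)=0\text{ for almost all }v .
\end{equation}
The same holds over each finite extension of $K$, so we may enlarge $K$ freely. Now $B$ is a smooth projective curve over the constant field $\F_q$ of $K$. Put $k=\overline\F_q$, and choose $t\in M$ transcendental over $K$.

\subsection{Contact points}
For $b\in B(k)$, let $w_b$ be the valuation attached to a place of $\Kbar$ above $b$. Put $t(b)=\infty$ if $w_b(t)<0$, and $t(b)=a$ if $w_b(t-a)>0$ for some $a\in k$. In these cases $b$ is a \emph{contact point}, and the place of $K$ below it is a \emph{contact place}. At every other point the residue of $t$ is transcendental over $k$. By \eqref{star}, the map $b\mapsto t(b)$ has finite fibers.

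\begin{lemma}\label{onto}
After adding an element of $K$ to $t$, the following hold over $K$ and over all its finite extensions.
\begin{enumerate}
\item There is a place $v_0$ with $w_{v_0}(t)<0$ such that $v_0(\kappa(t))$ is a negative integer.
\item Every $a\in k$ equals $t(b)$ for some contact point $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\nu_b(g)\in\Zh$ for the valuation of $\kappa(g)$ at $b$, and put $d(t)=-\sum_{t(b)=\infty}\nu_b(t)$. Choose $v_0$ with $w_{v_0}(t)\ge0$. Choose $c\in K$ whose only pole is at $v_0$, of order $m>0$. By Lemma \ref{kummer}, $v_0(\kappa(t+c))=-m$ and $d(t+c)=d(t)+m\deg v_0$. For suitable $m$ this is nonzero. Replace $t$ by $t+c$.

Let $a\in k$, and extend the constants so that $a\in K$. Principal divisors have degree zero, so $\sum_b\nu_b(t-a)=0$. By Lemma \ref{kummer} this reads $\sum_{t(b)=a}\nu_b(t-a)=d(t)\ne0$. So the sum is not empty. Both properties clearly pass to finite extensions.
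\end{proof}

The contact places might have density zero. The next lemma is a substitute for Chebotarev's theorem.

\begin{lemma}\label{density}
Let $\chi:G\to\Z/\ell$ be a nonzero character. Then $\chi(\mathrm{Frob}_v)\ne0$ for infinitely many contact places $v$.
\end{lemma}

\begin{proof}
Suppose not. Let $Z$ be the finite set consisting of the places where $\chi$ ramifies and the contact places with $\chi(\mathrm{Frob}_v)\neq0$. Choose $v_1,v_2\notin Z$ with $\chi(\mathrm{Frob}_{v_1})=0$ and $\chi(\mathrm{Frob}_{v_2})\ne0$. Then $v_2$ is not a contact place.

Choose a nonconstant $h\in\F_p[T]$ that vanishes at none of the values of $t$ above $Z$, and put $u=1/h(t)$. Then $w_v(u)\geq0$ for $v\in Z$, and $u$ has transcendental residue at every non-contact place. By strong approximation there is $c\in K$ that vanishes on $Z$, has a simple pole at $v_2$, and is regular outside $\{v_1,v_2\}$.

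Let $g=1+cu$, and let $g_0\in K^\times$ represent $\kappa(g)$ modulo $\ell$th powers. By Artin reciprocity, the local symbols of $\chi$ at $g_0$ have sum zero. We compute them with Lemma \ref{kummer}. At $v\in Z$ the element $g_0$ is a local $\ell$th power, so the symbol vanishes. At $v\notin Z$ the symbol is $v(g_0)\chi(\mathrm{Frob}_v)$. This vanishes at $v_1$ and at the contact places. At the remaining places other than $v_2$ it vanishes because $w_v(g)=0$. Finally $v_2(g_0)\equiv-1\bmod\ell$, so the symbol at $v_2$ is nonzero. This is a contradiction.
\end{proof}

\begin{corollary}\label{compare}
Let $\rho_1,\rho_2$ be $\ell$-adic representations of $G$ that are unramified at almost all places. Suppose that their Frobenius characteristic polynomials agree at almost all contact places. Then their characters agree on an open subgroup.
\end{corollary}

\begin{proof}
Let $H$ be the image under $(\rho_1,\rho_2)$ of an open subgroup on which both are trivial modulo $\ell^2$. It is a pro-$\ell$ group. Let $W\subset H$ be the open set where the two characteristic polynomials differ. It is stable under conjugation and under $h\mapsto h^m$ for $m\in\Z_\ell^\times$.

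Suppose that $h\in W$. Choose an open normal subgroup $H_0$ with $hH_0\subset W$, and put $H_1=\langle h\rangle H_0$. Then $H_1/H_0$ is a nontrivial cyclic $\ell$-group, and every element of $H_1$ that maps to a generator lies in $W$. Let $L/K$ be the finite extension corresponding to $H_1$. Apply Lemma \ref{density} over $L$ to a surjection $H_1/H_0\to\Z/\ell$. It gives infinitely many contact places of $L$ whose Frobenius lies in $W$. These Frobenius elements are powers of Frobenius elements at contact places of $K$, a contradiction.
\end{proof}

\subsection{The elliptic curve of a section}
The following theorem is due to Drinfeld; see \cite[Thm.~2.1]{kp} and \cite[Prop.~19, Rem.~20]{snt}.

\begin{theorem}\label{drinfeld}
Let $\rho:G\to\mathrm{GL}_2(\Qlbar)$ be irreducible and unramified at almost all places, with cyclotomic determinant. Suppose that some inertia group has infinite image. Then the Frobenius traces of $\rho$ generate a number field $L_\rho$. There is an abelian variety $A/K$ of dimension $[L_\rho:\Q]$ with
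$$V_\ell(A)\otimes\Qlbar=\bigoplus_{\sigma:L_\rho\to\Qlbar}\rho^\sigma ,$$
where $\rho^\sigma$ has cyclotomic determinant and its Frobenius traces are obtained from those of $\rho$ by applying $\sigma$.
\end{theorem}

\begin{proposition}\label{elliptic}
After a finite extension of $K$ there are a nonconstant $y\in K$ and a finite set $\Delta\subset k$ with the following property. If $Q$ is a power of $q$ and $b$ is a contact point with $t(b)\in\F_Q-\Delta$, then $y(b)\in\F_Q$.
\end{proposition}

\begin{proof}
Let $\cE$ be the elliptic curve over $M$ given by
$$Y^2+XY=X^3-\frac{36X+1}{t-1728}.$$
It has $j$-invariant $t$ and discriminant $t^2/(t-1728)^3$. Its Tate modules are representations $\rho_\ell$ of $G$ with cyclotomic determinant. By \eqref{star}, $\rho_\ell(I)$ is pro-$p$ at almost all places. As in Proposition \ref{finite}, it follows that $\rho_\ell$ is unramified at almost all places.

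Let $b$ be a contact point with $a=t(b)\notin\{0,1728,\infty\}$. The decomposition group at $b$ acts as it does on the Tate module of the fiber $\cE_a$. So the Frobenius characteristic polynomial at $b$ is rational and independent of $\ell$.

At $v_0$ the curve $\cE$ is a Tate curve. Thus $T_\ell\cE$ is locally the extension of $\Z_\ell$ by $\Z_\ell(1)$ with class $\kappa(t)^{-1}$. By Lemma \ref{onto}(1), inertia at $v_0$ has infinite unipotent image.

The representation $\rho_\ell$ is absolutely irreducible on every open subgroup. Otherwise it would have a one-dimensional quotient there, necessarily trivial on a decomposition group above $v_0$. That character would have finite order by \cite[1.3.4]{del1}. This contradicts the Hasse bound at the contact points provided by Lemma \ref{onto}(2).

Fix one $\ell$ and apply Theorem \ref{drinfeld} to $\rho_\ell$. Each $\rho_\ell^\sigma$ has the same Frobenius polynomials as $\rho_\ell$ at almost all contact places. By Corollary \ref{compare}, after a finite extension of $K$ they all have the same character. The Frobenius traces of $\rho_\ell$ are then rational. A second application of Theorem \ref{drinfeld} gives an elliptic curve $E/K$ with $V_\ell(E)\cong V_\ell(\cE)$. Its $j$-invariant has a pole at $v_0$, so it is nonconstant.

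Now let $\ell\neq p$ be arbitrary. The representations $V_\ell(E)$ and $V_\ell(\cE)$ have the same Frobenius polynomials at almost all contact places. So they are isomorphic on an open normal subgroup. By Schur's lemma, $V_\ell(\cE)\cong V_\ell(E)\otimes\varepsilon_\ell$ for a character $\varepsilon_\ell$, and comparing determinants gives $\varepsilon_\ell^2=1$.

For large $\ell$ the module $E[\ell]$ is irreducible, since otherwise $j(E)$ would factor through $X_0(\ell)$. For such $\ell$ all stable lattices in $V_\ell(E)$ are homothetic. After replacing $E$ by an isogenous curve we therefore have
$$T_\ell(\cE)\cong T_\ell(E)\otimes\varepsilon_\ell\qquad\text{for all }\ell\ne p.$$
Put $y=j(E)$. Let $\Delta$ consist of $0$, $1728$, the supersingular $j$-invariants, and the finite values of $t$ at the points of bad reduction of $E$.

Let $a=t(b)\in\F_Q-\Delta$. Over a suitable finite field, $\cE_a$ and $E_b$ have isomorphic $\ell$-adic Tate modules for all $\ell\neq p$. So both are ordinary, with the same Frobenius $\varpi$. Their endomorphism rings are orders in $\Q(\varpi)$. These orders are maximal at $p$, and their completions at $\ell$ are determined by the Tate modules. Hence $\End(E_b)\cong\End(\cE_a)$.

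The $Q$-Frobenius of $\cE_a$ therefore gives an endomorphism of $E_b$ of degree $Q$ that is not divisible by $p$. Since $E_b$ is ordinary, this endomorphism or its dual is purely inseparable. So $E_b\cong E_b^{(Q)}$, that is, $y(b)^Q=y(b)$.
\end{proof}

\subsection{A pigeonhole argument}
Replacing $y$ by a $p$-power root, we may assume that $K/\F_q(y)$ is separable. Enlarge $K$ and $q$ so that $q\geq4$ and $K/\F_q(y)$ is Galois, with group $\Gamma$. Let $\Fr$ be the $q$-Frobenius of $B(k)$, and let $Q=q^n$.

If $y(b)\in\F_Q$, then $\Fr^n(b)=\gamma(b)$ for some $\gamma\in\Gamma$. Put $\delta=1/(2|\Gamma|)$. By Lemma \ref{onto}(2) and Proposition \ref{elliptic}, for each large $n$ there is $\gamma\in\Gamma$ such that
\begin{equation}\label{many}
\Sigma_n=\{\text{contact points }b:\Fr^n(b)=\gamma(b)\}\quad\text{has at least $\delta Q$ elements.}
\end{equation}

Choose distinct constants $c_1=0$, $c_2=1$, $c_3$, $c_4$ in $\F_q$, and choose $c_5=z\in K-K^p$. Let $S$ be a finite $\Gamma$-stable set of places that contains the poles of $z$ and all $v$ with $w_v(t-c_i)\ne0$ for some $i$. Take it so large that the ring of $S$-integers is principal. Let $\cU$ be the group of $S$-units.

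The next lemma uses the derivation method familiar from unit equations over function fields.

\begin{lemma}\label{derive}
Let $\alpha>\beta\geq1$ be powers of $q$. There is a finite set $\Xi\subset K$ with the following property. If $\xi\neq\eta$ are elements of $K$ and
$$h_i=\frac{\xi-c_i^\alpha}{\eta-c_i^\beta}\in\cU\qquad(i=1,\ldots,5),$$
then $\xi\in\Xi$ or $\eta\in\Xi$.
\end{lemma}

\begin{proof}
Let $p^e$ be the largest divisor of $\beta$ such that $\xi,\eta\in K^{p^e}$. There are finitely many possibilities for $e$. Take $p^e$th roots of $\xi$, $\eta$ and the $h_i$, and divide $\alpha$ and $\beta$ by $p^e$. For $i\leq 4$ the elements $c_i^\alpha=c_i^\beta$ become distinct constants $a_i$.

Let $\partial=d/dz$. The function $h\mapsto\partial h/h$ takes finitely many values on $\cU$, since $\cU/\cU^p$ is finite. Consider
$$\Lambda(T)=\frac{\partial\xi}{\xi-T}-\frac{\partial\eta}{\eta-T}\in K(T).$$
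It has numerator of degree at most $1$ and denominator of degree $2$. So it is determined by the four values $\Lambda(a_i)=\partial h_i/h_i$, and it lies in a finite set. If $\partial\xi$ or $\partial\eta$ is nonzero, then $\xi$ or $\eta$ is a pole of $\Lambda$, and we are done.

If both derivatives vanish, then $\beta=1$ by the choice of $e$, and $p$ divides $\alpha$. In this case $\partial h_5/h_5=1/(\eta-z)$, so $\eta$ lies in a finite set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
The degree of a function extends to a $\Gamma$-invariant norm on $\cU_\R=\cU\otimes\R$. Put $\epsilon=\delta/17$. The torus $(\cU_\R/\cU)^5$ is compact. So there is an $r$ such that, among any $r+1$ of its points, two are within $\epsilon$ of each other in every coordinate. Below, $O(1)$ denotes a quantity bounded independently of $n$.

Take $n$ large and $\gamma$ as in \eqref{many}, and put $N=Q^{|\Gamma|}-1$. Write $t-c_i=u_iy_i^N$ with $u_i\in\cU$ and $y_i\in M$. Let $b\in\Sigma_n$ lie outside $S$. Its residue field is contained in $\F_{N+1}$. The residue of $y_i$ at $b$ is algebraic and is fixed by the decomposition group, so it lies in $\F_{N+1}^\times$. Therefore
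$$u_i(b)=t(b)-c_i(b).$$

Define $\Phi:\cU\to\cU$ by $\Phi(u)=u^Q/(u\circ\gamma)$. Then $\Phi(u)(b)=1$ for all these $b$. On $\cU_\R$ the map $\Phi$ is invertible and has operator norm at most $2Q$. Apply the choice of $r$ to the points $(q^j\Phi^{-1}u_i)_i$ for $0\le j\le r$. We obtain powers $\beta<\alpha\le q^r$ of $q$ and elements $m_i\in\cU$ such that
$$h_i:=u_i^{\alpha-\beta}/\Phi(m_i)\quad\text{has degree at most }2\epsilon Q .$$
At the same points $b$,
$$h_i(b)=\frac{t(b)^\alpha-c_i(b)^\alpha}{t(b)^\beta-c_i(b)^\beta}.$$
Discard the $O(1)$ points with $t(b)^\alpha=t(b)^\beta$. At least $\delta Q-O(1)$ points remain, and $h_1(b)\neq h_2(b)$ at each of them. Put
$$\eta=\frac{1-h_2}{h_1-h_2},\qquad\xi=h_1\eta .$$
Then $\eta(b)=t(b)^\beta$ and $\xi(b)=t(b)^\alpha$ at the remaining points. In particular $\xi\ne\eta$ and $\eta\neq c_i^\beta$.

The function $\xi-c_i^\alpha-h_i(\eta-c_i^\beta)$ vanishes at all the remaining points, and its degree is at most $16\epsilon Q+O(1)$. For large $n$ it is therefore zero. By Lemma \ref{derive}, $\xi$ or $\eta$ lies in a finite set that is independent of $n$.

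Letting $n\to\infty$, we find one $x\in K$ and one power $\alpha$ of $q$ such that $t(b)^\alpha=x(b)$ for infinitely many contact points $b$. Then $w_v(t^\alpha-x)>0$ for infinitely many $v$. This contradicts \eqref{star}.
\end{proof}

\section{The Proofs of Theorems 1 and 2}

We need a multiplicative form of N\'eron's specialization theorem.

\begin{lemma}\label{neron}
Suppose that $K$ has transcendence degree at least $2$ and contains $\mu_\ell$. Let $\Spec O\subset B$ be a nonempty affine open subset. Then $O^\times\to k(v)^\times$ is injective for infinitely many places $v$ of $O$.
\end{lemma}

\begin{proof}
Put $\cU=O^\times$ and $L=K(\cU^{1/\ell})$. Write $K$ as a finite separable extension of $K_0(z)$, with $K_0$ infinite and finitely generated. By Hilbert's irreducibility theorem, infinitely many of the $K_0$-valuations $z=a$ are inert in $L$. Almost all of them give places $v$ of $O$. For these $v$ the map $\cU/\cU^\ell\to k(v)^\times/k(v)^{\times\ell}$ is injective.

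Since $\mu_\ell\subset\cU$, it follows that the kernel of $\cU\to k(v)^\times$ is $\ell$-divisible. It is finitely generated, so it consists of roots of unity. Roots of unity inject into $k(v)^\times$, so the kernel is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness is contained in Proposition \ref{valuation}. We prove existence by induction on the transcendence degree $d$ of $K$. By Corollary \ref{dichotomy} we may assume that $R^b=R$. For $d=1$ this is excluded by Proposition \ref{base}. Let $d\geq2$.

\smallskip
\emph{Step 1: refining the local valuations.} We claim that for each place there are a closed subgroup $D'\subset D$, with $D'P=D$, and a $D'$-invariant valuation $w'$ of $\Omega$ that extends $\vbar$ and has residue field $\overline{k(v)}$.

Let $\lambda$ be the residue field of $w_\vbar$, and put $J=J_{w_\vbar}$. If $\lambda=\overline{k(v)}$ there is nothing to prove. Otherwise $\lambda$ is separably closed of transcendence degree one over $\overline{k(v)}$. The surjection $D/J\to G_{k(v)}$ has pro-$p$ kernel, and $\mathrm{cd}_p\,G_{k(v)}\le1$. So it splits \cite[I.3.4, II.2.2]{serre}. Let $D'\supset J$ be the preimage of a complement. Then $D'P=D$, because $I=JP$.

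Choose $\tau\in\lambda^{D'}$ transcendental over $k(v)$. The action of $D'/J$ on $\lambda$ gives a section for the generic point $\Spec k(v)(\tau)$ of $\P^1_{k(v)}$. The field $k(v)$ has transcendence degree $d-1\geq1$. By induction, $D'$ fixes a nontrivial valuation of $\lambda$ that is trivial on $\overline{k(v)}$. Its composite with $w_\vbar$ is the required $w'$.

\smallskip
\emph{Step 2: Kummer classes are algebraic.} Let $u\in R^\times$. Pass to a finite extension of $K$ over which $u$ is fixed by $G$ and $\mu_\ell\subset K$. Make any choice of the pairs $(D',w')$ over this field.

Both $u$ and $u^{-1}$ are bounded. By Proposition \ref{finite}, $w_v(u)=w'(u)=0$ for almost all $v$. By Lemma \ref{kummer}, $\kappa(u)\in\cU\otimes\Zh$, where $\cU=O^\times$ for a sufficiently small factorial open subset $\Spec O\subset B$.

For almost all $v$, the $w'$-residue $u_v$ of $u$ is nonzero and is fixed by $D'$. So it lies in $(k(v)^\pf)^\times$. Reducing the equations $u=cy^n$, with $c\in\cU$, gives
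\begin{equation}\label{residue}
\text{the image of }\kappa(u)\text{ in }\widehat{k(v)^\times}\text{ is }u_v .
\end{equation}

By Lemma \ref{neron}, we can choose such a $v$ for which $\cU$ injects into $k(v)^\times$. Let $\cV$ be a finitely generated direct summand of $k(v)^\times$ that contains $\cU$ and a $p$-power of $u_v$. The ring $\Zh$ is faithfully flat over $\Z[1/p]$. So $\cU\otimes\Zh$ injects into $\cV\otimes\Zh$, and it meets $\cV[1/p]$ in $\cU[1/p]$. Now \eqref{residue} shows that
$$\kappa(u)\in\cU[1/p]\subset(K^\pf)^\times .$$
Denote this element by $e(u)$. Applying \eqref{residue} again, $u_v$ is the residue of $e(u)$ for almost all $v$.

\smallskip
\emph{Step 3: the point.} Kummer classes are compatible with finite extensions and with conjugation. So we have defined a $G$-equivariant homomorphism $e:R^\times\to\Kbar^\times$, which is the identity on $\Kbar^\times$.

Suppose that $u_1+\cdots+u_m=0$ with $u_i\in R^\times$. Work over a finite extension suitable for all the $u_i$. By Step 2, $e(u_1)+\cdots+e(u_m)$ has residue zero at almost all places, so it is zero. Every element of $R$ is a sum of units, by Lemma \ref{units}. Hence $e$ extends to a $G$-equivariant $\Kbar$-algebra homomorphism $R\to\Kbar$.

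If $U$ is the generic point, there is no such homomorphism, so the case $R^b=R$ does not occur. If $U$ is an affine curve, the localization of $R$ at the kernel is a point of $\Omega$ fixed by $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{main}, $s(G_K)$ fixes exactly one point $\tilde x$ of $\Omega$. The image $x\in X(\Kbar)$ of $\tilde x$ is fixed by $G_K$, so it lies in $X(K^\pf)$. If $x\notin U$, then $s$ is cuspidal. If $x\in U$, the stabilizer of $\tilde x$ maps isomorphically to $G_K$, so $s$ is conjugate to $s_x$. Since $\tilde x$ is unique, distinct points give non-conjugate sections, and no $s_x$ is cuspidal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Theorem \ref{thm1} to $\A^1_K$. It shows that $s_x$ does not escape to infinity, and that $s_x$ determines the value at $x$ of every function. So $x\mapsto s_x$ is injective.

Suppose that $s$ does not escape to infinity. A function $f$ on a neighborhood of $s$ carries $s$ to the section of a unique point $e(f)\in K^\pf$. By functoriality, $e(h(f))=h(e(f))$ for all $h\in K[T]$. In particular $e$ extends to the perfection $A$ of the ring of functions on the tower of neighborhoods.

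For $c\in K$, the pullback by $s$ of the Artin--Schreier class of $cf$ is additive in $f$, and it equals the class of $c\,e(f)$. If $a\in K^\pf$ is nonzero, then $ca$ has nonzero Artin--Schreier class for some $c\in K$; this can be seen at a closed point of $B$. Hence $e$ is $K$-linear.

Now compare the coefficients of $c$ in the identity
$$e\big((f+cg)^{p+1}\big)=\big(e(f)+c\,e(g)\big)^{p+1},\qquad c\in K.$$
This gives $e(f^pg)=e(f)^pe(g)$. Every element of $A$ is a $p$th power, so $e$ is a ring homomorphism. It defines a point $x\in V(K^\pf)$ together with compatible lifts of $x$ to all neighborhoods of $s$. Therefore $s$ is conjugate to $s_x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $x\in X(K^\pf)$. A local parameter at $x$ gives a point of $U$ with values in the Hahn series field $K^\pf((T^\Q))$, whose absolute Galois group is $G_K$. This point gives a section of \eqref{seq} that lifts the section $s_x$ of $\pi_1(X)$. Together with Theorem \ref{thm1}, this proves (1) and (2). Part (3) is a case of Theorem \ref{thm1}, since $\M_{g,n}$ has dimension $3g-3+n\geq2$.
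\end{proof}

\end{document}
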